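# Ricci shrinkers with nonnegative isotropic curvature are locally symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify complete gradient shrinking Ricci solitons with nonnegative isotropic curvature in every dimension. They are the finite quotients of products of compact symmetric spaces with Euclidean spaces. If the isotropic curvature is positive at one point, the soliton is a quotient of $S^n$ or $S^{n-1}\times\mathbb R$. No curvature bound or uniform pinching is assumed. This answers a question of Li–Ni–Wang and of Naff. The main step shows that positive isotropic curvature on a shrinker is automatically uniform.

## 1. Introduction

A *shrinker* is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that $\mathrm{Ric}+\nabla^2f=\frac12g$. It has *nonnegative isotropic curvature* if
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge 0$$
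for all orthonormal four-frames. It is *PIC* if this inequality is always strict. It is *uniformly PIC* if the left side is at least $\theta\,\mathrm{scal}>0$ for some constant $\theta>0$.

**Theorem A.** *A shrinker of dimension $n\ge4$ has nonnegative isotropic curvature if and only if it is a finite quotient of $N^m\times\mathbb R^{n-m}$, where $0\le m\le n$ and $N$ is a compact simply connected symmetric space with $\mathrm{Ric}=\frac12g$.*

**Theorem B.** *A shrinker of dimension $n\ge4$ whose isotropic curvature is nonnegative everywhere and positive at one point is a finite quotient of the round $S^n$ or the round $S^{n-1}\times\mathbb R$.*

Both theorems are new in every dimension $n\ge5$. They follow from known results together with the following theorem, whose proof occupies most of the paper.

**Theorem C.** *Every PIC shrinker of dimension $n\ge5$ is uniformly PIC.*

### Previous results

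Li, Ni and Wang [LNW] proved Theorems A and B for $n=4$, and asked whether the PIC classification holds in higher dimensions. For $n\ge5$, the known results need an additional hypothesis.

* **Uniform PIC.** Naff [Na] classified uniformly PIC shrinkers for $n\ge12$, using Brendle's pinching cones [B4], and asked whether uniformity can be dropped. Z. Chen [C1, C2] extended this classification to $n\ge9$, and Cho [Cho] extended the pinching estimate to $n=8$. Brendle and Tsiamis [BT] recently classified uniformly PIC shrinkers in all dimensions.
* **PIC with further conditions.** Z. Chen [C2] treated PIC shrinkers for which $\nabla^2f$ is 2-nonnegative and the curvature is weakly PIC1 at some point.
* **Stronger nonnegativity.** Munteanu and Wang [MW] classified shrinkers with nonnegative curvature operator. Li and Ni [LN] classified weakly PIC1 shrinkers, that is, those for which $M\times\mathbb R$ has nonnegative isotropic curvature.
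* **Special metrics.** Theorem A is due to Brendle [B1] for Einstein metrics, and follows from [LN] for Kähler metrics.

Theorem A also determines the Type I singularity models of noncompact flows, where positivity need not be uniform.

**Corollary D.** *Let $g(t)$, $t\in[0,T)$, be a complete Ricci flow with nonnegative isotropic curvature and $|R|\le C/(T-t)$. Every Type I blow-up limit at a singular point is a finite quotient of a shrinking $N^m\times\mathbb R^{n-m}$, with $N$ compact symmetric and $m\ge2$.*

Indeed, such limits are nonflat shrinkers by [EMT]. We make no claim about ancient solutions that are not self-similar.

### Outline of the proof of Theorem C

For small $b>0$ we write down two linear curvature inequalities that together imply uniform PIC. On a given compact set they hold once $b$ is small. Let $\ell\ge0$ measure their failure elsewhere.

The usual continuity method does not apply, because we have no global pinching to start from. Instead we estimate the growth of $\ell$ at every point where it is positive. We obtain
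$$\Delta_f\ell\ \ge\ \big(1-\lambda_{n-1}-\lambda_n-C\sqrt b\;\mathrm{scal}\big)\,\ell ,$$
where $\lambda_{n-1},\lambda_n$ are the two largest Ricci eigenvalues (§§3–4).

One always has $\lambda_{n-1}+\lambda_n\le\mathrm{scal}$, but this bound just fails to make $e^{\theta f}$ a barrier at infinity. The borderline geometry is the product of the cigar soliton with $\mathbb R^{n-2}$, and noncollapsing excludes it (§5). A maximum principle outside a compact set then gives $\ell\equiv0$ (§6).

The two inequalities are modelled on the Böhm–Wilking transformation [BW] and on Brendle's first family of cones [B4]. Proposition 3.2 is a substitute for a condition in that family, and holds without any pinching. The idea of bounding the growth rate of a curvature defect by the scalar curvature comes from [BCW]. A sum of two Ricci curvatures appears as the growth rate of a different defect in [C2]. Excluding the cigar by noncollapsing goes back to Perelman [P1].

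## 2. Preliminaries

In §§2–6 we assume $n\ge5$. The letters $C,c$ denote positive constants that depend only on $n$ and may change from line to line.

### Algebra

Let $R$ be an algebraic curvature tensor. We write $s$ for its scalar curvature and $\lambda_1\le\dots\le\lambda_n$ for its Ricci eigenvalues, and set
$$\Lambda=\lambda_{n-1}+\lambda_n .$$
Let $\mathcal C$ be the cone of curvature tensors with nonnegative isotropic curvature.

Extend tensors complex multilinearly. An orthonormal frame determines $z=(e_1+ie_2)/\sqrt2$, $w=(e_3+ie_4)/\sqrt2$ and the isotropic plane $\sigma=\mathrm{span}_{\mathbb C}(z,w)$. Put
$$R(\sigma)=R(z,w,\bar z,\bar w)=\tfrac14(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}).$$
Every unit vector in $\sigma$ has the form $(e+ie')/\sqrt2$ with $e,e'$ orthonormal.

A symmetric tensor $A$ defines a Hermitian form $A(u,\bar v)$ on $\sigma$, with trace $\mathrm{tr}_\sigma A$ and determinant $\det_\sigma A$. The Kulkarni–Nomizu product
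$$(A\wedge B)_{ijkl}=A_{ik}B_{jl}-A_{il}B_{jk}-A_{jk}B_{il}+A_{jl}B_{ik}$$
satisfies $(A\wedge g)(\sigma)=\mathrm{tr}_\sigma A$ and $(A\wedge A)(\sigma)=2\det_\sigma A$.

Hamilton's quadratic term $Q=Q(R)$ is
$$Q_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big).$$
With $(R*A)_{ik}=\sum_{p,q} R_{ipkq}A_{pq}$, we have $\mathrm{Ric}(Q)=2R*\mathrm{Ric}$ and $s(Q)=2|\mathrm{Ric}|^2$. We use the standard identities (see [BW], [B3, §2])
$$Q(R-B\wedge g)=Q(R)-2\,\mathrm{Ric}\wedge B-2(R*B)\wedge g+Q(B\wedge g),\tag{2.1}$$
$$Q(B\wedge g)=(n-2)B\wedge B+2(\mathrm{tr}B)\,B\wedge g-2B^2\wedge g+|B|^2\,g\wedge g.\tag{2.2}$$

In an orthonormal frame, define
$$K_p=\tfrac12(R_{1p1p}+R_{2p2p})\quad(p\ge3),$$
$$k=k(e_1,e_2)=\sum_{p\ge3}K_p=\tfrac12(\mathrm{Ric}_{11}+\mathrm{Ric}_{22})-R_{1212}.$$
In an ordered Ricci eigenframe, put $r=\frac12(\lambda_1+\lambda_2)$. Then $R_{1212}=r-k$, and so
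$$\mathrm{Ric}(Q)(z,\bar z)=2r^2+2\sum_{p\ge3}K_p(\lambda_p-r).\tag{2.3}$$

We use the following elementary fact several times.

**(E)** If three or more real numbers have nonnegative pairwise sums, then at most one is negative, and each is bounded in absolute value by their total.

**Lemma 2.1.** *Let $R\in\mathcal C$. In every orthonormal frame:*

1. $|R|\le Cs$.
2. $K_p+K_q\ge|R_{12pq}|$ *for distinct $p,q\ge3$. Hence* $|K_p|\le k$.
3. $s-2\,\mathrm{Ric}_{nn}\ge c\,(K_3+K_4)\ge0$. *Hence $\lambda_n\le s/2$ and $\Lambda\le s$.*

*Proof.* Part 1 is standard for $n\ge5$; see [Na, Lemma 4.2]. Part 2 follows from the frames $(e_1,e_2,e_p,\pm e_q)$ and (E).

For part 3, consider $\sigma\mapsto R(\sigma)$ on the isotropic planes orthogonal to $e_n$. This function is nonnegative. Its mean is a positive multiple of the scalar curvature of $R|_{e_n^\perp}$, which is $s-2\,\mathrm{Ric}_{nn}$. It lies in a fixed finite-dimensional space of continuous functions, so its maximum is at most $C$ times its mean. Finally, $K_3+K_4$ is the sum of two of its values. ∎

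### Shrinkers

Normalize $f$ so that $s+|\nabla f|^2=f$, and let $\Delta_f=\Delta-\nabla_{\nabla f}$. Then
$$\Delta_ff=\tfrac n2-f,\qquad \Delta_fR=R-Q(R),$$
and $f$ is proper [CZ]. If the isotropic curvature is nonnegative, then $0\le s\le f$ and $|R|\le Cf$. By the strong maximum principle, either $s>0$ everywhere or $M$ is flat.

Let $L$ be a linear function of the components of a curvature tensor in an orthonormal frame. We always extend a frame at a point by parallel transport along radial geodesics. At that point we then have
$$\Delta_f\big(L(R)\big)=L(R)-L(Q).\tag{2.4}$$

### Quoted results

Besides standard facts, Theorem C uses the following three results.

**(Q1)** [BS1, Ng] If $T\in\mathcal C$ and $T(\sigma)=0$, then $Q(T)(\sigma)\ge0$.

**(Q2)** [LN, Proposition 4.1] A shrinker with nonnegative isotropic curvature satisfies $\lambda_1+\lambda_2\ge0$.

**(Q3)** [LW, §9] For each shrinker there is $\kappa>0$ such that $\mathrm{vol}\,B(x,\rho)\ge\kappa\rho^n$ whenever $s\le\rho^{-2}$ on $B(x,\rho)$.

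The further results needed for Theorems A and B are stated in §7.

## 3. An inequality that needs no pinching

The following maximum principle uses the barrier from [Na].

**Lemma 3.1.** *Let $L$ be a linear function of the curvature components. Suppose that $L(Q(R))\ge0$ whenever $R\in\mathcal C$ and $L(R)<0$. Then $L(R)\ge0$ in every orthonormal frame on every shrinker with nonnegative isotropic curvature.*

*Proof.* Let $\varphi=(f+n)^2+1$. Then
$$\Delta_f\varphi=2(f+n)(\tfrac n2-f)+2|\nabla f|^2\le n^2<\varphi ,$$
and $|R|/\varphi\to0$ at infinity. If the conclusion fails, then $-L(R)/\varphi$ attains a positive maximum $\varepsilon$ on the frame bundle. At the maximum, (2.4) gives
$$0\le\Delta_f\big(L(R)+\varepsilon\varphi\big)<L(R)+\varepsilon\varphi=0,$$
a contradiction. ∎

**Proposition 3.2.** *There is $\omega=\omega(n)$ such that, on every shrinker with nonnegative isotropic curvature, every orthonormal pair satisfies*
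$$\tfrac14(\mathrm{Ric}_{11}-\mathrm{Ric}_{22})^2\le\omega\,s\,k(e_1,e_2).\tag{3.1}$$

*Proof.* Let $R\in\mathcal C$, and let $p,q$ range over $3,\dots,n$. Define
$$K_{pq}=\tfrac12(R_{1p1q}+R_{2p2q}),\qquad E_{pq}=\tfrac12(R_{1p1q}-R_{2p2q}),\qquad F_{pq}=\tfrac12(R_{1p2q}+R_{1q2p}),$$
$$G_{pq}=R_{12pq}=R_{1p2q}-R_{1q2p},\qquad \alpha_p=R_{12p2},\qquad \beta_p=R_{121p}.$$
Put $d=\frac12(\mathrm{Ric}_{11}-\mathrm{Ric}_{22})=\mathrm{tr}\,E$ and $\mathcal N=(|E|^2+|\alpha|^2+|\beta|^2)^{1/2}$. We regard $k$ and $d$ as linear functions of the curvature tensor.

The definition of $Q$ gives
$$\begin{aligned}
Q_{1212}&=2R_{1212}^2+2|\alpha|^2+2|\beta|^2+\tfrac32|G|^2+2|K|^2-2|E|^2-2|F|^2,\\
\mathrm{Ric}(Q)_{11}&=2R_{1212}\mathrm{Ric}_{22}+4\sum_p\beta_p\mathrm{Ric}_{2p}+2\sum_{p,q}(K+E)_{pq}\mathrm{Ric}_{pq},\\
\mathrm{Ric}(Q)_{22}&=2R_{1212}\mathrm{Ric}_{11}+4\sum_p\alpha_p\mathrm{Ric}_{1p}+2\sum_{p,q}(K-E)_{pq}\mathrm{Ric}_{pq}.
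\end{aligned}$$
Subtracting the last two lines and using $|R|\le Cs$, we obtain
$$|d|\le C\mathcal N,\qquad |d(Q)|\le Cs\,\mathcal N.\tag{3.2}$$
The same formulas give
$$\begin{aligned}k(Q)={}&2R_{1212}\,k+2\sum_{p,q}K_{pq}\mathrm{Ric}_{pq}-2|K|^2-\tfrac32|G|^2\\&+2|E|^2+2|F|^2+2\sum_p\alpha_p(\mathrm{Ric}_{1p}-\alpha_p)+2\sum_p\beta_p(\mathrm{Ric}_{2p}-\beta_p).\end{aligned}$$
Lemma 2.1(2), applied in a frame that diagonalizes $K$, gives $|K|+|G|\le Ck$. So the first line on the right is at least $-Csk$.

The function $\vartheta\mapsto k(\cos\vartheta\,e_1+\sin\vartheta\,e_p,\,e_2)$ is nonnegative on $\mathbb R$, and its second derivative is bounded by $Cs$. Its derivative at $0$ is $\mathrm{Ric}_{1p}-2\alpha_p$. Hence $(\mathrm{Ric}_{1p}-2\alpha_p)^2\le Csk$, and
$$2\alpha_p(\mathrm{Ric}_{1p}-\alpha_p)\ge\alpha_p^2-(\mathrm{Ric}_{1p}-2\alpha_p)^2\ge\alpha_p^2-Csk .$$
Rotating $e_2$ gives the same estimate for the terms with $\beta_p$. Therefore
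$$k(Q)\ge\mathcal N^2-Csk.\tag{3.3}$$

Fix $t\in\mathbb R$ and let $L=k-2td+\omega t^2s$. If $L(R)<0$, then $k\le2|td|\le C|t|\mathcal N$. By (3.2), (3.3) and $s(Q)\ge2s^2/n$,
$$L(Q)\ge\mathcal N^2-C|t|\,s\,\mathcal N+\tfrac{2\omega}{n}t^2s^2 .$$
Here $C$ does not depend on $\omega$ or $t$, so the right side is nonnegative if $\omega=\omega(n)$ is large. By Lemma 3.1, $k-2td+\omega t^2s\ge0$ on the shrinker for every $t$. This gives $d^2\le\omega sk$. ∎

## 4. Growth of the pinching defect

Fix $\eta=\frac1{4n}$. For $b>0$ and an orthonormal frame, define
$$L_1(R)=R(\sigma)-b\,\mathrm{tr}_\sigma\mathrm{Ric}+(1+2\eta)b^2s,\qquad L_2(R)=\tfrac1n\big(\mathrm{Ric}(z,\bar z)-(1-\eta)bs\big).$$
The *defect* of $R$ is
$$\ell_b(R)=\max_{\text{frames}}\ \max\{0,\,-L_1(R),\,-L_2(R)\}.$$
If $\ell_b(R)=0$, then for every isotropic plane
$$R(\sigma)\ge\big(2(1-\eta)-(1+2\eta)\big)b^2s=\big(1-\tfrac1n\big)b^2s.\tag{4.1}$$

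**Proposition 4.1.** *There are constants $b_0,C_0>0$, depending only on $n$, with the following property. Let $0<b\le b_0$. Let $R\in\mathcal C$ satisfy $\lambda_1+\lambda_2\ge0$, and let (3.1) hold for all orthonormal pairs. Suppose $\ell=\ell_b(R)>0$. Then there are a frame and $L\in\{L_1,L_2\}$ such that*
$$L(R)=-\ell,\qquad L(Q)\ge-\big(\Lambda+C_0\sqrt b\,s\big)\,\ell .$$

*Proof.* Since $R\ne0$, we may scale so that $s=1$. Then $|\mathrm{Ric}|^2\ge\frac1n$ and $\frac2n\le\Lambda\le1$. Since $R(\sigma)\ge0$, $\mathrm{tr}_\sigma\mathrm{Ric}\le1$ and $\mathrm{Ric}(z,\bar z)\ge0$, we have $\ell\le b$. Set
$$a=\tfrac12\big((1+2\eta)b^2+\ell\big),\qquad B=b\,\mathrm{Ric}-ag,\qquad T=R-B\wedge g .$$
In every frame $T(\sigma)=L_1(R)+\ell\ge0$. Thus $T\in\mathcal C$.

**Case 1: $L_1(R)=-\ell$ in some frame.**

Let $x\le y$ be the eigenvalues of the Hermitian form $\mathrm{Ric}$ on $\sigma$. Each equals $\frac12(\mathrm{Ric}(e,e)+\mathrm{Ric}(e',e'))$ for some orthonormal pair. Using also $L_2(R)\ge-\ell$ in every frame and $R(\sigma)\ge0$, we find
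$$x\ge0,\qquad x\ge(1-\eta)b-n\ell,\qquad 2y\le\Lambda,\qquad \ell\le b(x+y)\le2by.\tag{4.2}$$

Since $T(\sigma)=0$, (Q1) gives $Q(T)(\sigma)\ge0$. We have
$$2(\mathrm{Ric}\wedge B)(\sigma)=4bxy-2a(x+y),\qquad 2R*B=b\,\mathrm{Ric}(Q)-2a\,\mathrm{Ric}.$$
So (2.1) yields
$$Q(\sigma)-b\,\mathrm{tr}_\sigma\mathrm{Ric}(Q)\ge4bxy-4a(x+y)-Q(B\wedge g)(\sigma).$$
Next, $a\le C(b^2+\ell)\le Cb$ and $\mathrm{tr}_\sigma(\mathrm{Ric}^2)\ge y^2$. So (2.2) yields
$$Q(B\wedge g)(\sigma)\le b^2\big[2(n-2)xy+2(x+y)-2y^2+2|\mathrm{Ric}|^2\big]+C(b^3+b\ell).$$
Combine these two inequalities and add $(1+2\eta)b^2s(Q)=(2+4\eta)b^2|\mathrm{Ric}|^2$. The result is
$$\begin{aligned}L_1(Q)\ge{}&\big(4b-2(n-2)b^2\big)xy-4(1+\eta)b^2(x+y)+2b^2y^2+\tfrac{4\eta}{n}b^2\\&-2\ell(x+y)-C(b^3+b\ell).\end{aligned}\tag{4.3}$$

Suppose first that $x\le\sqrt b$. By (4.2), $4bxy\ge4(1-\eta)b^2y-Cb\ell$. Hence
$$L_1(Q)\ge b^2\Big[2y^2-8\eta y+\tfrac{4\eta}n-C\sqrt b\Big]-\big(2y+C\sqrt b\big)\ell .$$
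The bracket is at least $\frac{4\eta}n-8\eta^2-C\sqrt b=\frac1{2n^2}-C\sqrt b$, which is positive for small $b$.

Suppose instead that $x>\sqrt b$. Then $b^2(x+y)+b^3\le Cb^{3/2}xy$. By (4.2), $bxy\ge\frac12\ell x$. For small $b$, (4.3) therefore gives
$$L_1(Q)\ge\big(4-C\sqrt b\big)bxy-2\ell(x+y)-Cb\ell\ge-\big(2y+C\sqrt b\big)\ell .$$

In both situations $L_1(Q)\ge-(\Lambda+C\sqrt b)\ell$, as required.

**Case 2: $L_2(R)=-\ell$ in some frame.**

Such a frame minimizes $\mathrm{Ric}(z,\bar z)$, so we may replace it by an ordered Ricci eigenframe. Put
$$r=\tfrac12(\lambda_1+\lambda_2),\qquad d=\tfrac12(\lambda_2-\lambda_1),\qquad \mu_p=\lambda_p-r\quad(p\ge3).$$
Then $0\le r\le b$, $\ 0\le d\le\mu_3\le\dots\le\mu_n$, and $\sum_p\mu_p=1-nr\le1$. For $p\ge3$ let
$$\tau_p=\tfrac12(T_{1p1p}+T_{2p2p})=K_p-b(r+\lambda_p)+2a,\qquad \tau=\sum_{p\ge3}\tau_p .$$
Since $T\in\mathcal C$, the $\tau_p$ have nonnegative pairwise sums, and $\tau\ge0$. Also $|\tau_p-K_p|\le Cb$. So (3.1) gives
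$$\tau\ge d^2/\omega-Cb.\tag{4.4}$$

Insert $K_p=\tau_p+b(r+\lambda_p)-2a$ into (2.3), and use $\sum_{p\ge3}(\lambda_p^2-r^2)=|\mathrm{Ric}|^2-2d^2-nr^2$. We obtain
$$\begin{aligned}\tfrac n2L_2(Q)&=r^2+\sum_pK_p\mu_p-(1-\eta)b|\mathrm{Ric}|^2\\&\ge\sum_p\tau_p\mu_p-2bd^2+\tfrac\eta nb-Cb^2-\ell.\end{aligned}\tag{4.5}$$

We claim that
$$\sum_p\tau_p\mu_p\ge c\,\min\{d\tau,\tau^2\}-Cb^2.\tag{4.6}$$

Suppose $\tau_n\ge0$. At most one $\tau_q$ is negative, and in that event $\tau_q(\mu_q-d)+\tau_n(\mu_n-d)\ge0$. Hence $\sum_p\tau_p(\mu_p-d)\ge0$, which proves (4.6).

Suppose $\tau_n=-\nu<0$. Then $\tau_p\ge\nu$ for $3\le p<n$, so
$$A:=\sum_{p=3}^{n-1}(\tau_p-\nu)=\tau-(n-4)\nu\ge0.$$
Moreover,
$$\sum_p\tau_p\mu_p\ge dA+\nu\Big(\sum_{p=3}^{n-1}\mu_p-\mu_n\Big)=dA+\nu\big(1-2\lambda_n-(n-2)r\big).$$
By Lemma 2.1(3), $1-2\lambda_n\ge c(K_3+K_4)\ge c\nu-Cb$. Young's inequality now gives
$$\sum_p\tau_p\mu_p\ge dA+c\nu^2-Cb^2 .$$
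Either $A\ge\tau/2$ or $(n-4)\nu\ge\tau/2$, so (4.6) follows.

We now show that $\frac n2L_2(Q)\ge-\ell$ for small $b$. If $d^2\le\frac\eta{4n}$, then (4.5) and (4.6) give
$$\tfrac n2L_2(Q)\ge\tfrac\eta{2n}b-Cb^2-\ell\ge-\ell .$$
If $d^2>\frac{\eta}{4n}$, then $\tau\ge c$ by (4.4), and (4.5) and (4.6) give
$$\tfrac n2L_2(Q)\ge c-Cb-\ell\ge-\ell .$$
Thus $L_2(Q)\ge-\frac2n\ell\ge-\Lambda\ell$. ∎

## 5. Excluding cigars at infinity

We first identify the equality case of $\Lambda\le s$ on steady solitons.

**Lemma 5.1.** *Let $(X^n,g,h)$ be a complete nonflat steady soliton, so that $\mathrm{Ric}+\nabla^2h=0$. Suppose it has nonnegative isotropic curvature and $\lambda_1+\lambda_2\ge0$. If $\Lambda=s$ at one point, then the universal cover of $X$ is the product of a cigar soliton with $\mathbb R^{n-2}$.*

*Proof.* On a steady soliton, $\Delta_h\mathrm{Ric}=-2R*\mathrm{Ric}$. Taking the trace and applying the strong maximum principle gives $s>0$. Let
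$$u=s-\Lambda=\lambda_1+\dots+\lambda_{n-2}\ge0 .$$
By (E), $|\lambda_i|\le u$ for $i\le n-2$. The inequality $\lambda_n\le s/2$ says that $\lambda_n-\lambda_{n-1}\le u$. So in an ordered eigenframe,
$$\sum_{i\le n-2}(R*\mathrm{Ric})_{ii}=\sum_{i\le n-2}\sum_jR_{ijij}\lambda_j\ge2\lambda_n\,k(e_{n-1},e_n)-Csu\ge-Csu .$$
After the frame is extended, the smooth function $\sum_{i\le n-2}\mathrm{Ric}(e_i,e_i)$ touches $u$ from above. Hence $\Delta_hu\le Csu$ in the barrier sense. Since $u$ vanishes somewhere, the strong maximum principle gives $u\equiv0$.

Consequently $\mathrm{Ric}=\frac s2P$, where $P$ is a smooth field of orthogonal projections of rank two. Since $\mathrm{tr}P$ and $|P|^2$ are constant,
$$\langle P,g-P\rangle=0,\qquad\langle\nabla P,g-P\rangle=0,\qquad\langle\Delta P,g-P\rangle=|\nabla P|^2 .$$
Pairing the equation for $\mathrm{Ric}$ with $g-P$ gives
$$\tfrac s2|\nabla P|^2=-2s\,k(e_{n-1},e_n)\le0 .$$
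So $P$ is parallel, and the universal cover splits as $\Sigma^2\times Y$ with $Y$ Ricci-flat.

Restricting $h$ to a slice makes $\Sigma$ a complete steady gradient soliton with positive curvature. It is therefore a cigar ([H]; see [CK, Ch. 2]). Finally, $|R_Y|\le Cs_\Sigma$ at every point of the product, by Lemma 2.1(1). Since $\inf s_\Sigma=0$, the factor $Y$ is flat. ∎

**Proposition 5.2.** *Let $M$ be a noncompact shrinker with nonnegative isotropic curvature. There are $\delta\in(0,\frac12]$ and $F>0$ such that $\Lambda\le(1-\delta)s$ at every point where $f\ge F$ and $s\ge f/4$.*

*Proof.* Suppose not. Then there are points $x_i$ with
$$f_i:=f(x_i)\to\infty,\qquad s(x_i)\ge f_i/4,\qquad \Lambda(x_i)/s(x_i)\to1 .$$
Let $g_i=f_i\,g$. Since $|\nabla\sqrt f|\le\frac12$, we have $f/f_i\to1$ uniformly on $B_{g_i}(x_i,\rho)$ for each fixed $\rho$.

The Ricci flow associated with the shrinker is $g(t)=(1-t)\phi_t^*g$, where $\partial_t\phi_t=(1-t)^{-1}\nabla f\circ\phi_t$ and $\phi_0=\mathrm{id}$. For $t\le0$ we have $f\circ\phi_t\le f$, and so $|R_{g(t)}|\le Cf$. The rescaled flows $f_i\,g(t/f_i)$ therefore have curvature at most $C$ on $B_{g_i}(x_i,\rho)\times[-1,0]$ for large $i$.

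Shi's estimates and (Q3) now give a subsequence of $(M,g_i,x_i)$ converging smoothly to a complete manifold $(X,g_\infty,x_\infty)$. In this limit, $\mathrm{vol}\,B(x,\rho)\ge\kappa\rho^n$ whenever $s<\rho^{-2}$ on $\overline{B(x,\rho)}$.

The functions $h_i=f-f_i$ satisfy
$$h_i(x_i)=0,\qquad|\nabla h_i|^2_{g_i}\le f/f_i,\qquad \mathrm{Ric}_{g_i}+\nabla^2h_i=\frac{g_i}{2f_i}.$$
So they subconverge smoothly to a steady soliton potential on $X$. The limit has nonnegative isotropic curvature, and $\lambda_1+\lambda_2\ge0$ by (Q2). At $x_\infty$ we have $\Lambda=s\ge\frac14$. By Lemma 5.1, $X$ is covered by the product of a cigar with $\mathbb R^{n-2}$.

The cigar is asymptotic to a flat cylinder. So for every $\rho$, this product contains a closed ball of radius $\rho$ on which $s<\rho^{-2}$ and whose volume is at most $C'\rho^{n-1}$, with $C'$ independent of $\rho$. Its image in $X$ is a ball with the same two properties. For large $\rho$ this contradicts the lower volume bound. ∎

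## 6. Proof of Theorem C

Let $M$ be a PIC shrinker. If $M$ is compact there is nothing to prove, so assume it is noncompact.

**Step 1: $\lambda_1+\lambda_2>0$ everywhere.** By (Q2), $\lambda_1+\lambda_2\ge0$. Suppose equality holds at a point, and take an ordered eigenframe there. The function $\mathrm{Ric}(z,\bar z)$ has a zero minimum at that point. So (2.3) and (2.4) give $\sum_{p\ge3}K_p\lambda_p\le0$.

By PIC, there is $\varepsilon>0$ such that the numbers $K_p-\varepsilon$ have nonnegative pairwise sums. The numbers $\lambda_3,\dots,\lambda_n$ lie in $[0,s/2]$ and have total $s$. We claim that $\sum_p(K_p-\varepsilon)\lambda_p\ge0$. This is clear if no $K_p-\varepsilon$ is negative. If $K_q-\varepsilon=-\nu<0$, then the sum is at least $\nu(s-2\lambda_q)\ge0$. Hence $\sum_pK_p\lambda_p\ge\varepsilon s>0$, a contradiction.

**Step 2: a barrier.** Take $\delta$ and $F$ from Proposition 5.2, and increase $F$ so that $F\ge8n/\delta$. Let $\theta=1-\delta/2$ and $\psi=e^{\theta f}$. Then
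$$-\frac{\Delta_f\psi}{\psi}=\theta(1-\theta)f+\theta^2s-\frac{\theta n}2\ \ge\ \frac{3\delta}8f+(1-\delta)s-\frac n2 .$$
On $\{f\ge F\}$ we have $(1-\delta)s\ge\Lambda-\delta f/4$. Where $s\ge f/4$, this follows from Proposition 5.2. Where $s<f/4$, it follows from $\Lambda\le s$. Therefore
$$\Delta_f\psi\le-\Big(\Lambda+\frac{\delta}{16}f\Big)\psi\qquad\text{on }\{f\ge F\}.\tag{6.1}$$

**Step 3: choice of $b$.** The set $\{f\le F\}$ is compact. By PIC and Step 1, both $R(\sigma)$ and $\mathrm{Ric}(z,\bar z)$ have positive lower bounds on it. We can therefore choose $b\in(0,b_0]$ so small that $C_0\sqrt b\le\delta/16$ and the continuous function $\ell=\ell_b(R)$ vanishes on $\{f\le F\}$.

**Step 4: $\ell\equiv0$.** Since $\ell\le C|R|\le Cf$, the ratio $\ell/\psi$ tends to zero at infinity. Suppose it is not identically zero. Then it attains a positive maximum $\varepsilon$ at some point $x_0$, and $f(x_0)>F$.

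By (Q2) and Proposition 3.2, Proposition 4.1 applies at $x_0$. Take the frame and the function $L$ that it provides, and extend the frame. Near $x_0$,
$$L(R)+\varepsilon\psi\ge-\ell+\varepsilon\psi\ge0,$$
with equality at $x_0$. Using (2.4), (6.1) and $s\le f$, we find at $x_0$ that
$$0\le\Delta_f\big(L(R)+\varepsilon\psi\big)\le-\ell+\big(\Lambda+C_0\sqrt b\,s\big)\ell-\Big(\Lambda+\frac\delta{16}f\Big)\ell\le-\ell<0 .$$
This is a contradiction, so $\ell\equiv0$. By (4.1), $M$ is uniformly PIC. ∎

## 7. Proofs of Theorems A and B

We use the following results.

**(Q4)** [BT, Corollary 1.2(ii)] A uniformly PIC shrinker of dimension $n\ge4$ is a quotient of the round $S^n$ or $S^{n-1}\times\mathbb R$. For $n\ge12$ this is [Na, Theorem 1.4], and for $n\ge9$ it is in [C2].

**(Q5)** [BS2], [B2, Ch. 9] At an interior time of a Ricci flow with nonnegative isotropic curvature, the set of orthonormal four-frames with zero isotropic curvature is invariant under parallel transport. This is stated there for compact manifolds. The proof applies Bony's maximum principle in local charts of the frame bundle, and does not use compactness once nonnegativity is known. In particular, it applies to shrinkers.

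**(Q6)** [B1] A compact Einstein manifold with nonnegative isotropic curvature is locally symmetric.

**(Q7)** [LN, Theorem 1.2] A simply connected Kähler shrinker with nonnegative orthogonal bisectional curvature is a product of compact Hermitian symmetric spaces and a flat factor.

**(Q8)** Simply connected shrinkers of dimension at most three are Euclidean spaces, $S^2$, $S^3$ or $S^2\times\mathbb R$ [H, P2, NW, CCZ]. Those of dimension four with nonnegative isotropic curvature are $\mathbb R^4$, $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$, $S^2\times\mathbb R^2$ and $S^3\times\mathbb R$ [LNW]. All metrics here are the standard ones.

Shrinkers have finite fundamental group [W]. So in both proofs we may assume that $M$ is simply connected.

*Proof of Theorem B.* If some four-frame had zero isotropic curvature, then by (Q5) there would be such a frame at every point. So $M$ is PIC. For $n\ge5$, apply Theorem C and (Q4). For $n=4$, the only PIC spaces in (Q8) are $S^4$ and $S^3\times\mathbb R$. ∎

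*Proof of Theorem A.* The listed spaces have nonnegative curvature operator, and hence nonnegative isotropic curvature.

For the converse, use the de Rham decomposition to write $M$ as a product of a Euclidean space and nonflat irreducible factors. Restricting $f$ to a slice makes each factor a shrinker. Each factor of dimension at least four has nonnegative isotropic curvature. We show that every irreducible factor $M'$ is compact and symmetric.

If $m=\dim M'\le4$, this follows from (Q8). So let $m\ge5$. Since $M'$ is not flat, its scalar curvature is positive. By Berger's holonomy classification, one of the following three cases occurs.

* **$M'$ is Einstein.** It is compact by Myers' theorem, and symmetric by (Q6).

* **$M'$ is Kähler.** The tensor $\nabla^2f=\frac12g-\mathrm{Ric}$ is $J$-invariant, so $M'$ is a Kähler shrinker. If $U,V$ are orthonormal vectors of type $(1,0)$, then $U$ and $\bar V$ span an isotropic plane. The curvature of that plane is the bisectional curvature of $U$ and $V$. So (Q7) applies.

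* **$M'$ has holonomy $SO(m)$.** This group acts transitively on orthonormal four-frames. If one frame had zero isotropic curvature, then by (Q5) all frames at that point would. The scalar curvature would then vanish there, which is impossible. So $M'$ is PIC. By Theorem B and irreducibility, it is a round sphere.

Finally, a compact irreducible symmetric space is Einstein. Thus $\nabla^2f$ is a constant multiple of $g$ on $M'$, and compactness forces that multiple to be zero. Hence $\mathrm{Ric}=\frac12g$ on $M'$. ∎

## References

[BCW] R. Bamler, E. Cabezas-Rivas, B. Wilking, *The Ricci flow under almost non-negative curvature conditions*, Invent. Math. 217 (2019).

[BW] C. Böhm, B. Wilking, *Manifolds with positive curvature operators are space forms*, Ann. of Math. 167 (2008).

[B1] S. Brendle, *Einstein manifolds with nonnegative isotropic curvature are locally symmetric*, Duke Math. J. 151 (2010).

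[B2] S. Brendle, *Ricci Flow and the Sphere Theorem*, Grad. Stud. Math. 111, AMS, 2010.

[B3] S. Brendle, *Ricci flow with surgery in higher dimensions*, Ann. of Math. 187 (2018).

[B4] S. Brendle, *Ricci flow with surgery on manifolds with positive isotropic curvature*, Ann. of Math. 190 (2019).

[BS1] S. Brendle, R. Schoen, *Manifolds with 1/4-pinched curvature are space forms*, J. Amer. Math. Soc. 22 (2009).

[BS2] S. Brendle, R. Schoen, *Classification of manifolds with weakly 1/4-pinched curvatures*, Acta Math. 200 (2008).

[BT] S. Brendle, R. Tsiamis, *Ricci flow on manifolds with positive isotropic curvature in all dimensions*, arXiv:2610.02325.

[CCZ] H.-D. Cao, B.-L. Chen, X.-P. Zhu, *Recent developments on Hamilton's Ricci flow*, Surv. Differ. Geom. 12 (2008).

[CZ] H.-D. Cao, D. Zhou, *On complete gradient shrinking Ricci solitons*, J. Differential Geom. 85 (2010).

[C1] Z. Chen, *Manifolds with positive isotropic curvature of dimension at least nine*, arXiv:2410.21078.

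[C2] Z. Chen, *On shrinking Ricci solitons with positive isotropic curvature in higher dimensions*, arXiv:2509.13183.

[Cho] J. H. Cho, *Pinching cones for positive isotropic curvature in dimensions seven and eight*, arXiv:2608.26598.

[CK] B. Chow, D. Knopf, *The Ricci Flow: An Introduction*, AMS, 2004.

[EMT] J. Enders, R. Müller, P. Topping, *On Type-I singularities in Ricci flow*, Comm. Anal. Geom. 19 (2011).

[H] R. Hamilton, *The Ricci flow on surfaces*, Contemp. Math. 71 (1988).

[LN] X. Li, L. Ni, *Kähler–Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature*, J. Math. Pures Appl. 138 (2020); arXiv:1903.02615.

[LNW] X. Li, L. Ni, K. Wang, *Four-dimensional gradient shrinking solitons with positive isotropic curvature*, Int. Math. Res. Not. (2018); arXiv:1603.05264.

[LW] Y. Li, B. Wang, *Heat kernel on Ricci shrinkers*, Calc. Var. Partial Differential Equations 59 (2020); arXiv:1901.05691.

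[MW] O. Munteanu, J. Wang, *Positively curved shrinking Ricci solitons are compact*, J. Differential Geom. 106 (2017).

[Na] K. Naff, *Shrinking Ricci solitons with positive isotropic curvature*, arXiv:1905.10305.

[Ng] H. Nguyen, *Isotropic curvature and the Ricci flow*, Int. Math. Res. Not. (2010).

[NW] L. Ni, N. Wallach, *On a classification of gradient shrinking solitons*, Math. Res. Lett. 15 (2008).

[P1] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[P2] G. Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.

[W] W. Wylie, *Complete shrinking Ricci solitons have finite fundamental group*, Proc. Amer. Math. Soc. 136 (2008).
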